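\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ed}{\Delta_e}
\newcommand{\ham}{\Delta_H}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\leaf}{leaf}

\title{Gap Edit Distance Below Factor Three Requires Almost Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

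\begin{document}
\maketitle

\begin{abstract}
The edit distance between two strings of length $n$ can be approximated within factor $1+\eps$ in time $n^{1+o(1)}$ [OpenAI, 2026], and within much larger factors in sublinear time. When the distance is $\Theta(n)$, the best lower bound for a constant-factor approximation has been about $\sqrt n$ [Batu et al., STOC 2003], and it comes from counting queries.

We show that under the Strong Exponential Time Hypothesis the true exponent is $1$, for every factor between $1$ and $3$. For every $\eps>0$ there is $\kappa>0$ such that distinguishing distance at most $\kappa n$ from distance more than $(3-\eps)\kappa n$ takes randomized time $n^{1-o(1)}$. This holds for binary strings, and even if each string may first be preprocessed separately in any polynomial time. It follows that edit distance cannot be estimated in truly sublinear time within additive error $\eps_0n$, for an absolute constant $\eps_0>0$. For every polynomial threshold $t$, the $t$ vs $(3-\eps)t$ gap problem takes time $t^{1-o(1)}$.

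Our reduction makes an alignment act as the prover of an interactive protocol. Each message of the prover is a cyclic shift, and hence is secret-shared between a position of one string and a position of the other.
\end{abstract}

\section{Introduction}

The \emph{edit distance} $\ed(x,y)$ is the least number of insertions, deletions and substitutions that turn a string $x$ into a string $y$. For strings of length $n$, computing it exactly takes time $n^{2-o(1)}$ under the Strong Exponential Time Hypothesis (SETH) \cite{BI15}. Approximation is much cheaper. Subpolynomial and polylogarithmic factors \cite{AO12,AKO10}, and later constant factors \cite{CDGKS18,AN20}, were obtained in time approaching linear. Mao and Rubinstein \cite{MR26} then reached factor $1+\eps$ in slightly subquadratic time, and a recent preprint of OpenAI \cite{OAI26} does so in time $n^{1+o(1)}$. What remains is to understand how far \emph{below} linear time one can go.

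\paragraph{Sublinear time}
Algorithms that do not read their whole input are studied through the \emph{$t$ vs $T$ gap problem}: report \texttt{close} if $\ed(x,y)\le t$ and \texttt{far} if $\ed(x,y)>T$. Batu et al.\ \cite{BEK03} introduced it for $T=\Omega(n)$. Goldenberg, Krauthgamer and Saha \cite{GKS19} solved the $t$ vs $\Theta(t^2)$ problem in time $\tilde O(n/t+t^3)$, and a series of papers has since reduced both the gap and the time \cite{KS20,BCR20,GKKS22,BCFN22a,BCFK24}. The last of these solves the $t$ vs $t^{1+o(1)}$ problem in time $O(n/t+t^{2+o(1)})$.

\paragraph{Is a constant gap possible?}
The natural target of this line of work is $T=O(t)$, which for Hamming distance takes time $O(n/t)$. Bringmann, Cassis, Fischer and Kociumaka \cite[Question 1]{BCFK24} ask whether a constant gap can be solved in truly sublinear time, meaning time $n^{1-\Omega(1)}$ whenever $t\ge n^{\Omega(1)}$. Two observations suggest that it might be.
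\begin{itemize}
\item Up to subpolynomial factors, the best known lower bound is $n/t+\sqrt n$ \cite{BEK03,AN10}. For Ulam distance, that is, for strings without repeated symbols, a constant gap is indeed solvable in time $\tilde O(n/t+\sqrt n)$ \cite{AN10}.
\item For $t=\Theta(n)$ the problem is one of tolerant property testing. An alignment that is noticeably better than expected must be better on a constant fraction of the positions, so it should be visible in a small sample.
\end{itemize}
We show that the answer is negative for every constant below $3$.

\subsection{Results}

We use the randomized form of SETH \cite{IP01}: for every $\eta>0$ there is $k$ such that $k$-SAT on $N$ variables has no bounded-error algorithm with running time $O(2^{(1-\eta)N})$.

Our lower bound holds even in the preprocessing model of \cite{GRS20}. There, an algorithm first processes $x$ and $y$ separately, possibly with shared random bits. It then has to answer with probability at least $2/3$, given random access to the two results. An ordinary sublinear-time algorithm is one that skips the first step.

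\begin{theorem}\label{thm:main}
Assume SETH. For every $\eps\in(0,1]$ there is $\kappa>0$ such that the following holds for all constants $\delta,C>0$. No algorithm that preprocesses $x,y\in\zo^n$ separately in time $O(n^C)$ can then distinguish, in time $O(n^{1-\delta})$, between the cases
\begin{itemize}
\item \texttt{close}: $\ed(x,y)\le\kappa n$, and
\item \texttt{far}: $\ed(x,y)>(3-\eps)\kappa n$.
\end{itemize}
\end{theorem}

The algorithm of \cite{OAI26} solves this problem in time $n^{1+o(1)}$ without preprocessing, so the exponent is tight. Notice that neither the gap nor $\kappa$ depends on $\delta$. In particular, taking $\eps=1$ and $\eps_0=\kappa/2$ rules out additive approximation with a \emph{fixed} error.

\begin{corollary}\label{cor:additive}
Assume SETH. There is an absolute constant $\eps_0>0$ such that for no $\delta>0$ can the edit distance of $x,y\in\zo^n$ be estimated within $\pm\eps_0n$ in time $O(n^{1-\delta})$.
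\end{corollary}

Padding extends the bound to smaller thresholds.

\begin{corollary}\label{cor:all}
Assume SETH. For all constants $a,\eps,\delta\in(0,1)$, the $t$ vs $(3-\eps)t$ gap problem on $\zo^n$ with $t=\lfloor n^a\rfloor$ cannot be solved in time $O(t^{1-\delta})$, even after separate polynomial-time preprocessing.
\end{corollary}

Without preprocessing, the lower bound for these gaps is therefore $n/t+t^{1-o(1)}$. This improves on $n/t+\sqrt n$ by a polynomial factor for every $a>1/2$.

The difficulty does not lie in finding out what the strings are. One of them can even be fixed in advance.

\begin{theorem}\label{thm:fixed}
Assume SETH. For every $\eps\in(0,1]$ there are $\kappa>0$ and an infinite family of binary strings $y$, each bit of which is computable in time $|y|^{o(1)}$, with the following property. For no $\delta>0$ is there an algorithm that preprocesses $y$ in polynomial time and then, given query access to $x\in\zo^n$ with $n=|y|$, distinguishes $\ed(x,y)\le\kappa n$ from $\ed(x,y)>(3-\eps)\kappa n$ in time $O(n^{1-\delta})$.
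\end{theorem}

On the inputs used to prove Theorem~\ref{thm:fixed}, the answer can be found with only $2^{O((\log\log n)^2)}$ queries (Remark~\ref{rem:queries}). We also show that Theorem~\ref{thm:main} holds under a hypothesis weaker than SETH, and that it has an analogue for the longest common subsequence.

We prove nothing about gaps of $3$ or more. The triangle inequality stops our reduction exactly there (Remark~\ref{rem:three}). Our constant $\kappa$ is also very small, namely $2^{-2^{O(1/\eps)}}$.

\paragraph{Previous Work}
Earlier lower bounds for the gap problem count queries or communication. Besides \cite{BEK03,AN10}, they include tight bounds for non-adaptive algorithms \cite{GKKS22}, bounds for the asymmetric model in which $y$ is known \cite{AKO10}, and communication bounds \cite{AK10}. Both \cite{GKKS22} and \cite{BCFK24} ask whether stronger lower bounds hold for \emph{time}. They pose this for polynomial and subpolynomial gaps respectively, whereas our result concerns constant gaps. With separate preprocessing, a gap of $n^{o(1)}$ is solvable in time $t\cdot n^{o(1)}$ \cite{BCFN22b}.

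Fine-grained hardness of approximation is known for \emph{collections} of strings. The distributed PCP framework \cite{ARW17} turns communication protocols into reductions from SETH. Rubinstein \cite{Rub18} used it to show that finding the closest pair among many strings is hard within a factor $1+\eps$, where $\eps$ tends to $0$ as the exponent approaches its optimum. Chen, Goldwasser, Lyu, Rothblum and Rubinstein \cite{CGLRR19} used protocols with many rounds to obtain large gaps for the pair with the longest common subsequence. To our knowledge, Theorem~\ref{thm:main} is the first SETH-based hardness of a constant-factor approximation for the edit distance of a single pair of strings.

\subsection{Techniques}

In the usual reductions, $x$ and $y$ are lists of gadgets, and a satisfying assignment makes one pair of gadgets cheap to align. Its effect on the distance is negligible. We need a single assignment, out of $n^{1-o(1)}$ candidates, to lower the cost almost everywhere. So we let the assignment be the \emph{shift} $s$ at which $x$ is compared with $y$.

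This creates a difficulty. The character $x_i$ depends only on $i$, and the character $y_{i+s}$ only on $i+s$. Neither position says anything about $s$; together they form an additive secret sharing of it. Think of them as two players, Alice and Bob, who must check that the shared value satisfies a formula, and whose only tool is one comparison of characters.

The alignment can help them, because it may also make smaller shifts inside smaller blocks. We arrange the strings in nested blocks. Some digits of a position act as public coins, over which the cost is averaged. Other digits are shifted by the alignment, which minimizes the cost and thus acts as a prover, Merlin. Repeating a block many times makes one shift cheap. Changing that shift in response to a later coin stays expensive, so Merlin is committed to his messages. Nested cyclic shifts of this kind appear in the query lower bound of \cite{AKO10}, and the use of interactive protocols follows \cite{CGLRR19}.

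All of Merlin's messages arrive secret-shared, so we need a protocol that processes them linearly. We use the sum-check protocol for inner products \cite{LFKN92,AW09}, in the folding form of \cite{BCC16}, which has no intermediate checks. It reduces set disjointness on a universe of size $u$ to disjointness on a universe of size $\mathrm{polylog}(u)$. Iterating until the universe has constant size is what keeps $\kappa$ constant.

For the last step, consider the bipartite graph that joins disjoint sets. Merlin must name a set of edges connecting Alice's set to Bob's. That he has done so is a linear condition, and he pays for each edge. One edge suffices when the sets are disjoint, and at least three are needed otherwise. This is the distance between cosets of the cycle code of the graph; quotients by codes and by shifts were used for non-embeddability by Khot and Naor \cite{KN06}.

\paragraph{Organization}
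Section~\ref{sec:prelims} explains how the cost of an alignment is charged to parts of $x$. It then defines the games that our strings simulate and presents the final step just described. Section~\ref{sec:main} contains the reduction, its analysis and the two extensions. Two elementary lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries: The Grid Graph and Masked Games}\label{sec:prelims}

\paragraph{Notation}
Logarithms are in base $2$, and $\ham$ is Hamming distance. A \emph{factor} of a string is a contiguous substring at a specified position. Products and powers of strings denote concatenation. Edit distance is a metric, is subadditive under concatenation, and is unchanged by appending a common suffix. Rotating a string cyclically by $r$ positions takes at most $2r$ edits.

\subsection{Charging the Cost of an Alignment}\label{sec:grid}

For $x,y\in\zo^n$, the grid graph has a vertex $(i,d)$ for every \emph{row} $0\le i\le n$ and \emph{diagonal} $d$ with $0\le i+d\le n$. From $(i,d)$ there are edges of weight $1$ to $(i+1,d-1)$ and to $(i,d+1)$. There is also an edge to $(i+1,d)$, of weight $0$ if $x_{i+1}=y_{i+d+1}$ and of weight $1$ otherwise. The distance from $(0,0)$ to $(n,0)$ is $\ed(x,y)$.

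Fix a shortest such path. The \emph{segment} of a factor $X=x_{a+1}\cdots x_b$ is the part of the path from its first vertex in row $a$ to its first vertex in row $b$. Let $\cost(X)$ be the weight of the segment. The \emph{image} of $X$ is the factor of $y$ that the segment consumes. The following is immediate.

\begin{fact}\label{fact:grid}
Costs of consecutive factors add up, and $\cost(x)\le\ed(x,y)$. Any two diagonals on the segment of $X$ differ by at most $\cost(X)$. The image of $X$ is within edit distance $\cost(X)$ of $X$.
\end{fact}

\subsection{Masked Games (and a Gap of Three)}\label{sec:games}

\begin{definition}\label{def:game}
A \emph{masked game} has $h$ rounds, with parameters $Q_i\ge16$ and $R_i\ge1$, where $R_h=1$. Round $i$ proceeds as follows.
\begin{enumerate}
\item A uniformly random \emph{coin} $c_i\in\Z_{Q_i}$ is announced to everyone.
\item Alice receives a uniformly random \emph{share} $\rho_i\in\Z_{R_i}$.
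\item Merlin chooses a \emph{message} $\pi_i\in\Z_{R_i}$, and Bob receives the share $\rho'_i=\rho_i+\pi_i$.
\end{enumerate}
Alice and Bob do not communicate. At the end, Alice computes a \emph{label} $(\sigma,\beta)$, a pair of bit vectors, from her \emph{view} $A=(c_1,\rho_1,\dots,c_h,\rho_h)$. Bob computes a label $(\sigma',\beta')$ from his view $B=(c_1,\rho'_1,\dots,c_h,\rho'_h)$. The \emph{score} is $\min\{3,\ham(\beta,\beta')\}$ if $\sigma=\sigma'$, and is $3$ otherwise.
\end{definition}

Merlin sees everything that has happened so far and tries to minimize the expected score. For complete views let $\val(A,B)$ be the score. For views of the first $i-1$ rounds that have the same coins, let
\begin{equation}\label{eq:val}
\val(A,B)=\Exp_{c\in\Z_{Q_i}}\ \Exp_{\rho\in\Z_{R_i}}\ \min_{\rho'\in\Z_{R_i}}\val\big((A,c,\rho),(B,c,\rho')\big).
\end{equation}
The \emph{value} of the game is $\val$ at the empty views. A strategy of Merlin is \emph{blind} if $\pi_i$ never depends on the share $\rho_i$ of the same round. Our honest strategies are blind, and our soundness bounds hold for all strategies.

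To \emph{toss a coin} means to play a round with $R_i=1$. When Merlin \emph{sends} an element of $\Z_R$, we play a round with $R_i=R$ and $Q_i=16$, and the players ignore its coin.

Our games repeatedly turn a list of conditions into an instance of set disjointness.

\begin{fact}\label{fact:lookup}
Consider $J$ conditions, where the $j$-th is determined by what Bob knows together with a string $\theta_j\in\zo^r$ that Alice knows. Let Alice take the set $\{(j,\theta_j):j\le J\}$. Let Bob take the set of all pairs $(j,\theta)$ such that condition $j$ would fail if $\theta_j=\theta$. These subsets of a universe of size $J2^r$ are disjoint if and only if all the conditions hold.
\end{fact}

As a warm-up, we show how to finish a game once the universe is small. For a universe $U$, let $(V,E)$ be the bipartite graph with one copy of every subset of $U$ on each side, and an edge between every two disjoint sets on opposite sides.

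\begin{lemma}\label{lem:three}
Suppose that Alice holds $a\subseteq U$ and Bob holds $b\subseteq U$. In $|E|+1$ further rounds they can produce labels in $\zo^V\times\zo^E$ such that:
\begin{itemize}
\item if $a\cap b=\emptyset$, then a blind strategy always achieves score $1$;
\item if $a\cap b\ne\emptyset$, then the score is $3$ whatever Merlin does.
\end{itemize}
\end{lemma}

\begin{proof}
Merlin sends one element of $\Z_2$ for each edge, and then an unused coin is tossed so that $R_h=1$. Let $\beta,\beta'\in\F_2^E$ be the shares of Alice and Bob. Let $\partial:\F_2^E\to\F_2^V$ map a set of edges to its set of odd-degree vertices. Regard $a$ as a left vertex and $b$ as a right vertex, with unit vectors $e_a,e_b$. The labels are
\[
(\sigma,\beta)=(\partial\beta+e_a,\ \beta),\qquad(\sigma',\beta')=(\partial\beta'+e_b,\ \beta').
\]
Thus $\sigma=\sigma'$ exactly when the edge set $\beta+\beta'$ sent by Merlin has odd degree at $a$ and $b$ and nowhere else. If $a$ and $b$ are disjoint, he sends the single edge between them. Otherwise, any such edge set contains a path from $a$ to $b$. The length of this path is odd and is not $1$, so $\ham(\beta,\beta')\ge3$.
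\end{proof}

\section{Lower Bound for Gap $3-\eps$}\label{sec:main}

Our theorems follow from one unconditional reduction.

\begin{proposition}\label{prop:main}
For every $\eps\in(0,1]$ there is $\kappa>0$ with the following property. Let $m$ be a large perfect square. Let $K_1,\dots,K_M$ be a list of $M\le2^{\sqrt m}$ clauses over $m$ Boolean variables, each with at most $\log m$ literals; empty and repeated clauses are allowed. Then there are a length $n$ with $2^m\le n\le2^{m+O(\sqrt m\log^2m)}$ and strings $x_S,y_T\in\zo^n$, for $S,T\subseteq[M]$, such that:
\begin{itemize}
\item if $\bigwedge_{j\in S\cap T}K_j$ is satisfiable, then $\ed(x_S,y_T)\le\kappa n$;
\item otherwise $\ed(x_S,y_T)>(3-\eps)\kappa n$.
\end{itemize}
Any given bit of $x_S$ can be computed from the list and $S$ in time $n^{o(1)}$, and likewise for $y_T$.
\end{proposition}

We first show how to shrink a disjointness instance (Section~\ref{sec:shrink}) and how to write labels in binary (Section~\ref{sec:encode}). We then describe the reduction (Section~\ref{sec:reduction}) and analyze it (Sections~\ref{sec:analysis}--\ref{sec:time}).

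Throughout, $\gamma=\eps/20$ and $\ell_0=\lceil6/\gamma\rceil\ge120$. We write $(V,E)$ for the graph of Lemma~\ref{lem:three} on a universe of size $2^{\ell_0}$. Constants in $O(\cdot)$ may depend on $\eps$.

\subsection{Shrinking the Universe}\label{sec:shrink}

\begin{lemma}\label{lem:shrink}
Suppose that Alice and Bob hold subsets of a universe of size $2^\ell$. In at most $8\ell$ further rounds, each with $Q_i,R_i\le2\ell^2$, they can obtain subsets of a universe of size $2^{\ell_0}$ such that:
\begin{itemize}
\item if the original sets are disjoint, then a blind strategy always makes the new sets disjoint;
\item otherwise, under every strategy, the new sets intersect with probability at least $1-\gamma$.
\end{itemize}
The players compute their new sets in time $2^{O(\ell)}$.
\end{lemma}

\begin{proof}
If $\ell\le\ell_0$, it suffices to pad the universe. Otherwise the players run the following \emph{phase}, over $\F_p$ for a prime $p\in[\ell^2,2\ell^2]$. Let $u$ and $v$ be the indicator vectors of the two sets, indexed by $\zo^\ell$.

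First, toss coins $\xi_1,\dots,\xi_\ell\in\F_p$. Alice multiplies each entry $u_{(i_1,\dots,i_\ell)}$ by $\xi_1^{i_1}\cdots\xi_\ell^{i_\ell}$. If the sets are disjoint, then $\langle u,v\rangle=0$. If not, then $\langle u,v\rangle$ is a nonzero multilinear polynomial in $\xi$, which vanishes with probability at most $\ell/p$.

Next, the players maintain field elements $g_A$ and $g_B$ respectively, both initially $0$. Their difference is the claimed inner product, and we call
\[
e=g_B-g_A-\langle u,v\rangle
\]
the \emph{error}. They repeat the following step $\ell$ times. Split the vectors into halves, $u=(u^0,u^1)$ and $v=(v^0,v^1)$. Merlin sends $\pi_1,\pi_2\in\F_p$, giving shares $\rho_1,\rho_2$ to Alice and $\rho'_1,\rho'_2$ to Bob. Then a coin $z\in\F_p$ is tossed, and the players set
\begin{align*}
u&\gets u^0+zu^1,& g_A&\gets\rho_1+zg_A+z^2\rho_2,\\
v&\gets zv^0+v^1,& g_B&\gets\rho'_1+zg_B+z^2\rho'_2.
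\end{align*}
Expanding the new inner product shows that the new error is
\[
\big(\pi_1-\langle u^0,v^1\rangle\big)+z\,e+z^2\big(\pi_2-\langle u^1,v^0\rangle\big).
\]
If $e=0$, Merlin keeps the error at $0$ by sending the two cross terms. They are determined by earlier rounds, so this strategy is blind. If $e\ne0$, the expression is a nonzero polynomial in $z$ that is fixed before $z$ is tossed. It vanishes with probability at most $2/p$.

After $\ell$ steps, $u$ and $v$ are scalars. The condition $e=0$ then depends only on Bob's data and on Alice's pair $(u,g_A)$. Fact~\ref{fact:lookup} turns it into a disjointness instance on a universe of size $2^{\ell'}$, where $\ell'=2\lceil\log p\rceil\le4\log\ell+4\le\ell/2$.

The phase has $4\ell$ rounds. It turns intersecting sets into disjoint ones with probability at most $3\ell/p\le3/\ell$. Repeat it while the current $\ell$ exceeds $\ell_0$, and then pad the universe. Since $\ell$ at least halves each time, there are at most $8\ell$ rounds in all, and the failure probabilities sum to at most $6/\ell_0\le\gamma$.
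\end{proof}

\subsection{Writing Labels in Binary}\label{sec:encode}

We need binary words in which changing one bit of $\beta$ has an exactly known cost, while changing $\sigma$ or any coin is expensive. The first ingredient is a standard code over an alphabet $\Gamma$ of constant size $2^{\lceil3/\gamma\rceil}$.

\begin{lemma}\label{lem:code}
For every $W$, one can construct in time $2^{O(W)}$ a map $\mathrm{Enc}:\zo^W\to\Gamma^W$ such that the images of distinct words have no common subsequence of length $\gamma W$ or more.
\end{lemma}

\paragraph{Cells}
Let $D=3(|E|+1)|\Gamma|+2$. Assign a distinct integer $r\in\{2,\dots,D-1\}$ to each triple $(g,j,f)\in\Gamma\times\{0,\dots,|E|\}\times\{1,2,3\}$, and define the \emph{spacer} $H_{g,j,f}=0\,1^r\,0^{D-r}$. Let $H_{g,j}=H_{g,j,1}H_{g,j,2}H_{g,j,3}$. For a letter $g\in\Gamma$ and a vector $\beta\in\zo^E$, define
\[
\cell(g,\beta)=H_{g,0}\ \beta_1\ H_{g,1}\ \beta_2\cdots\beta_{|E|}\ H_{g,|E|}.
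\]
All cells have the same length $w\ge12$, which depends only on $\eps$. We set
\[
\kappa=(1+\gamma)/w .
\]

\begin{lemma}\label{lem:cell}
Let $x$ and $y$ be concatenations of cells, with a fixed shortest path. Every cell $X=\cell(g,\beta)$ of $x$ with $\cost(X)\le2$ has a \emph{partner}. This is a cell $\cell(g,\beta')$ of $y$, with the same letter $g$, that overlaps the image of $X$ and satisfies $\ham(\beta,\beta')\le\cost(X)$. Distinct cells have distinct partners, in the same order.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\paragraph{Leaves}
Consider a complete view with coins $c_1,\dots,c_h$ and label $(\sigma,\beta)$. Its \emph{tag} is $\tau=(c_1,\dots,c_h,\sigma)$, written with $W=|V|+\sum_i\lceil\log Q_i\rceil$ bits. Its \emph{leaf} is the word of length $wW$ given by
\[
\leaf(\tau,\beta)=\prod_{j=1}^W\cell\big(\mathrm{Enc}(\tau)_j,\beta\big).
\]

\subsection{The Reduction}\label{sec:reduction}

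\paragraph{The Game}
Alice knows $S$ and Bob knows $T$. Divide the $m$ variables into $\sqrt m$ groups of size $\sqrt m$, and view an assignment to a group as a \emph{digit} in $\Z_R$, where $R=2^{\sqrt m}$.
\begin{enumerate}
\item Merlin sends $\sqrt m$ digits. Together they form an assignment $s$.
\item For each $j\in[M]$, consider the condition that $j\notin S\cap T$ or $s$ satisfies $K_j$. Given what Bob knows, it is determined by whether $j\in S$ and by Alice's shares of the at most $\log m$ digits that occur in $K_j$. The players apply Fact~\ref{fact:lookup} and obtain subsets of a universe of size $2^\ell$, with $\ell=O(\sqrt m\log m)$.
\item They apply Lemma~\ref{lem:shrink} and then Lemma~\ref{lem:three}.
\end{enumerate}
The parameters $h,Q_i,R_i$ do not depend on $S$ or $T$. If $\bigwedge_{j\in S\cap T}K_j$ is satisfiable, Merlin can send a satisfying assignment and continue honestly. This blind strategy always scores $1$. If it is unsatisfiable, the sets in step 2 intersect whatever he sends, so the value of the game is at least $3(1-\gamma)$.

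\paragraph{The Strings}
Let $\Lambda=\lceil2hw/\gamma\rceil$. Put $\Lambda_i=\Lambda$ if $R_i>1$ and $\Lambda_i=1$ otherwise. For a complete view $A$ of Alice, let $X(A)$ be its leaf. For a view $A$ of the first $i-1$ rounds, let
\begin{equation}\label{eq:block}
X(A)=\prod_{c=0}^{Q_i-1}\Bigg(\prod_{\rho=0}^{R_i-1}X(A,c,\rho)\Bigg)^{\Lambda_i}.
\end{equation}
Define $Y(B)$ in the same way from Bob's views and labels. The strings $x=x_S$ and $y=y_T$ are $X$ and $Y$ at the empty view. Note that $x$ does not depend on $T$, nor $y$ on $S$.

The occurrences in \eqref{eq:block} of words that belong to views of $i$ rounds are called \emph{blocks of level $i$}. They partition $x$, and likewise $y$, into factors of a common length $n_i$. Here $n_h=wW$, $n_{i-1}=Q_i\Lambda_iR_in_i$ and $n_0=n$.

\subsection{Analysis}\label{sec:analysis}

The next two lemmas hold for the strings built by \eqref{eq:block} from any masked game with labels in $\zo^V\times\zo^E$.

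\begin{lemma}\label{lem:close}
If a blind strategy always achieves score at most $1$, then $\ed(x,y)\le(1+\gamma)\,n/w$.
\end{lemma}

\begin{lemma}\label{lem:far}
If the game has value $\nu$, then $\ed(x,y)\ge(1-3\gamma)\,\nu\,n/w$.
\end{lemma}

The first gives $\ed(x,y)\le\kappa n$ in the satisfiable case. Whenever $\nu\ge3(1-2\gamma)$, and in particular in the unsatisfiable case, the second gives
\begin{equation}\label{eq:ratio}
\ed(x,y)\ge\frac{3(1-2\gamma)(1-3\gamma)}{1+\gamma}\,\kappa n\ge3(1-6\gamma)\,\kappa n>(3-\eps)\,\kappa n .
\end{equation}
These are the two distance bounds in Proposition~\ref{prop:main}.

\subsection{Proof of the Close Case}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Fix the blind strategy. We show by downward induction on $i$ that every pair of views $A,B$ that can arise after $i$ rounds satisfies
\[
\ed\big(X(A),Y(B)\big)\le n_i\Big(\frac1w+\frac{2(h-i)}{\Lambda}\Big).
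\]
For $i=h$, the tags are equal and $\ham(\beta,\beta')\le1$. The two leaves therefore differ in at most one bit per cell, and their distance is at most $W=n_h/w$.

Now let $A,B$ arise after $i-1$ rounds, and fix a coin $c$. Since the strategy is blind, Merlin's message $\pi$ is the same for all $\rho$. Rotating the part of $Y(B)$ that belongs to $c$ by $\pi$ blocks of level $i$ turns it into
\[
\Bigg(\prod_{\rho=0}^{R_i-1}Y(B,c,\rho+\pi)\Bigg)^{\Lambda_i},
\]
where $\rho+\pi$ is taken modulo $R_i$. This takes at most $2\pi n_i$ edits, which is at most a $2/\Lambda$ fraction of the length of the part. (If $R_i=1$, then $\pi=0$.) After these rotations, every block $X(A,c,\rho)$ lies opposite $Y(B,c,\rho+\pi)$, and the induction hypothesis applies to each such pair. Subadditivity completes the step.

At $i=0$ we obtain $\ed(x,y)\le n(1/w+2h/\Lambda)\le(1+\gamma)n/w$.
\end{proof}

\subsection{Proof of the Far Case}

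Fix a shortest path, with costs and images as in Section~\ref{sec:grid}. We have to show that the path cannot do better than a strategy of Merlin.

Say that a leaf $X$ of $x$ \emph{hits} a leaf $Y$ of $y$ if $\cost(X)<3W$, the leaf $Y$ overlaps the image of $X$, and their views have the same coins. A block of $x$ \emph{hits} a block of $y$ of the same level if some leaf of the former hits some leaf of the latter. The two blocks then have views with the same coins, and we write $\val(X,Y)$ for the value at these views. For a block $X$ of $x$, put
\[
\mu(X)=\min\{\val(X,Y):X\text{ hits }Y\},
\]
with $\mu(X)=3$ if $X$ hits nothing. Always $\mu(X)\le3$.

\begin{lemma}\label{lem:leaf}
Every leaf $X$ of $x$ satisfies $\cost(X)\ge(1-3\gamma)\,W\mu(X)$.
\end{lemma}

\begin{proof}
We may assume $\cost(X)<3W$. Then the image of $X$ has length at most $n_h+3W\le2n_h$, so it overlaps at most three consecutive leaves of $y$. Because $R_h=\Lambda_h=1$ and $Q_h\ge16$, these leaves have distinct last coins. Hence $X$ hits at most one of them.

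The partners of the cells of $X$ lie in these leaves. Consider one of the leaves whose tag differs from that of $X$. By Lemma~\ref{lem:cell}, the cells of $X$ with a partner in it spell a common subsequence of two distinct codewords. So there are fewer than $\gamma W$ such cells.

Discard them, for each such leaf. At least $(1-3\gamma)W$ cells of $X$ remain. A remaining cell without a partner costs at least $3\ge\mu(X)$. A remaining cell with a partner has it in a leaf $Y$ with the same tag as $X$. Then $X$ hits $Y$, their labels have $\sigma=\sigma'$, and the cell costs at least $\ham(\beta,\beta')\ge\val(X,Y)\ge\mu(X)$.
\end{proof}

The next lemma is what commits Merlin to his messages.

\begin{lemma}\label{lem:commit}
If a block $X$ of level $i<h$ hits two different blocks, then $\cost(X)\ge n_i/2$.
\end{lemma}

\begin{proof}
Write $\mathrm{pos}(\cdot)$ for the number of characters that precede a factor. Suppose that a leaf $X'$ of $X$ hits a leaf $Y'$ of a block $Y$ of level $i$. Let $d$ be the diagonal on which the segment of $X'$ starts. The image of $X'$ starts after position $\mathrm{pos}(X')+d$, has length at most $2n_h$, and overlaps $Y'$. Thus
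\[
\big|d-(\mathrm{pos}(Y')-\mathrm{pos}(X'))\big|\le2n_h\le 2n_i/16 .
\]
The two leaves have the same coin $c_{i+1}$, so they lie in the same one of the $Q_{i+1}$ equal parts of $X$ and of $Y$. Their offsets within $X$ and $Y$ therefore differ by at most $n_i/16$. It follows that $d$ is within $3n_i/16$ of $\mathrm{pos}(Y)-\mathrm{pos}(X)$.

Different blocks of level $i$ start at least $n_i$ apart. If $X$ hits two of them, its segment visits two diagonals that differ by at least $n_i-6n_i/16\ge n_i/2$. Now apply Fact~\ref{fact:grid}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
We show by downward induction on $i$ that every block $X$ of level $i$ satisfies
\begin{equation}\label{eq:far}
\cost(X)\ge(1-3\gamma)\,\frac{n_i}{w}\,\mu(X).
\end{equation}
For $i=h$ this is Lemma~\ref{lem:leaf}. Let $i<h$ and $X=X(A)$.

\textbf{Case 1: $X$ hits no block.} Then none of its sub-blocks hits anything. Summing \eqref{eq:far} over them gives the claim with $\mu(X)=3$.

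\textbf{Case 2: $X$ hits two or more blocks.} By Lemma~\ref{lem:commit}, $\cost(X)\ge n_i/2\ge3n_i/w$.

\textbf{Case 3: $X$ hits exactly one block $Y=Y(B)$.} An occurrence $X'$ of $X(A,c,\rho)$ in $X$ can hit only sub-blocks of $Y$ with the same coin $c$. Therefore
\[
\mu(X')\ge\min_{\rho'}\val\big((A,c,\rho),(B,c,\rho')\big).
\]
Every pair $(c,\rho)$ occurs equally often among the sub-blocks of $X$. By \eqref{eq:val}, the average of $\mu(X')$ is thus at least $\val(A,B)=\mu(X)$. Summing \eqref{eq:far} over the sub-blocks gives the claim.

Finally, at level $0$ we have $\mu(x)\ge\nu$ and $\cost(x)\le\ed(x,y)$.
\end{proof}

\subsection{Length and Time Analysis}\label{sec:time}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Only the length and the computation of bits remain. The game has $h=O(\sqrt m\log m)$ rounds. The ranges $R_i$ of the $\sqrt m$ digits multiply to $2^m$. All other $R_i$, and all $Q_i$ and $\Lambda_i$, are $m^{O(1)}$. Hence $W=O(\sqrt m\log^2m)$ and
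\[
n=wW\prod_iQ_i\Lambda_iR_i=2^{m+O(\sqrt m\log^2m)} .
\]
The mixed-radix expansion of a position gives a complete view and an offset within its leaf. The label of this view is computed in time $2^{O(\ell)}$, and the code in time $2^{O(W)}$. Both are $n^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that such an algorithm exists, and assume without loss of generality that $C\ge2$ and $\delta<1$. Let $\varphi$ be a $k$-CNF formula on $N$ variables, with its $M=O(N^k)$ distinct clauses. Let $m$ be the largest square not exceeding $N/(4C)$. Set $m$ variables aside and, as in \cite{Wil05}, split the others into two halves.

Let $K_j$ consist of those literals of the $j$-th clause that involve the $m$ variables. For an assignment $\alpha$ to the first half, let $S(\alpha)$ be the set of indices of the clauses that $\alpha$ does not satisfy. Define $T(\alpha')$ similarly for the second half. Then $\varphi$ is satisfiable if and only if $\bigwedge_{j\in S(\alpha)\cap T(\alpha')}K_j$ is satisfiable for some $\alpha,\alpha'$. For fixed $k$ and large $N$, Proposition~\ref{prop:main} applies to this list, with $n=2^{m+o(N)}$.

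Construct and preprocess all the strings $x_{S(\alpha)}$ and $y_{T(\alpha')}$. Then run the algorithm on every pair, undoing any changes it makes to memory. Repeat all of this $O(N)$ times independently and take majorities, so that with high probability every pair is decided correctly. The total time is
\[
\mathrm{poly}(N)\cdot\big(2^{(N-m)/2}\,n^C+2^{N-m}\,n^{1-\delta}\big)\le2^{3N/4+o(N)}+2^{(1-\delta/(4C))N+o(N)} .
\]
This is $O(2^{(1-\eta)N})$ for $\eta=\delta/(5C)$. Since $\eta$ does not depend on $k$, SETH fails.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Take an instance of length $n'$ from Theorem~\ref{thm:main} with parameter $\eps/2$, and let $t=\lceil\kappa n'\rceil$. For large $n'$ we have $(3-\eps/2)\kappa n'\ge(3-\eps)t$. There is an integer $n=\Theta(t^{1/a})$ with $\lfloor n^a\rfloor=t$, and $n\ge n'$ when $n'$ is large. During preprocessing, pad both strings with zeros to length $n$. This preserves their distance, and $t^{1-\delta}=O(n'^{\,1-\delta})$.
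\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
For each large square $m$, take the list of \emph{all} clauses with at most $\log m$ literals, so that $M=2^{O(\log^2m)}$. Let $y=y_{[M]}$. This string depends only on $m$ and $\eps$.

Suppose that an algorithm exists, with preprocessing time $O(n^C)$. Given $\varphi$, choose $m$ as in the proof of Theorem~\ref{thm:main} and preprocess $y$. Every assignment to the other $N-m$ variables reduces $\varphi$ to a set $S$ of clauses from the list. Run the algorithm on $x_S$, computing each queried bit in time $n^{o(1)}$. After amplification the total time is $2^{N/4+o(N)}+2^{N-m}n^{1-\delta+o(1)}$, which again contradicts SETH.
\end{proof}

\begin{remark}\label{rem:queries}
The last proof uses only $2^M$ strings $x_S$, where $M=2^{O((\log\log n)^2)}$. Query $\lceil(M+2)/\kappa\rceil$ random positions of the input, and pick any $x_{S'}$ consistent with the answers. By a union bound, with probability at least $2/3$ it is within Hamming distance $\kappa n$ of the input. Since $3-\eps\ge2$, it then lies on the same side of the gap. So $O(M)$ queries suffice on these inputs if time is unrestricted.
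\end{remark}

\begin{remark}\label{rem:three}
The constant $3$ in Proposition~\ref{prop:main} cannot be improved. Suppose that $S$ indexes an unsatisfiable set of clauses. The pairs $(x_S,y_\emptyset)$, $(x_\emptyset,y_\emptyset)$ and $(x_\emptyset,y_S)$ are all close, so $\ed(x_S,y_S)\le3\kappa n$. This is the triangle-inequality barrier familiar from closest-pair problems \cite{Rub18}.
\end{remark}

\subsection{A Weaker Hypothesis}

Following \cite{AHVW16}, consider the hypothesis that for every $\eta>0$ there is $k$ such that satisfiability of fan-in-two circuits with $N$ inputs, size $N^k$ and depth $\log^kN$ has no bounded-error $O(2^{(1-\eta)N})$-time algorithm. It is implied by SETH.

\begin{proposition}
Theorem~\ref{thm:main} holds under this hypothesis.
\end{proposition}

\begin{proof}
We use the protocol of Goldwasser, Kalai and Rothblum \cite{GKR15}, in the form given in \cite[Chapter 4]{Tha22}. For a circuit of polynomial size and polylogarithmic depth and an input $z\in\zo^N$, it is a public-coin proof over $\F_p$ that the circuit accepts $z$. It exchanges $\mathrm{polylog}(N)$ field elements, and has perfect completeness and soundness error $\mathrm{polylog}(N)/p$. Its verifier runs in time $\mathrm{poly}(N,\log p)$. The verifier uses $z$ only at the end, through one linear form $\sum_i\lambda_iz_i$ whose coefficients are determined by the coins.

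Split the input as $z=(\alpha,\alpha',s)$ as before, with Alice knowing $\alpha$ and Bob knowing $\alpha'$. Take a prime $p\in[m,2m]$. Merlin sends the digits of $s$ and then plays the prover of this protocol. Finally, he sends the contribution of each digit of $s$ to the linear form. Alice and Bob compute the contributions of $\alpha$ and $\alpha'$ themselves.

Replace the conditions in step 2 of the game by the following $\sqrt m+1$ conditions: each claimed contribution is correct, and the verifier accepts when the linear form is taken to be the sum of all contributions. Given what Bob knows, each condition depends on $O(\sqrt m\log m)$ bits known to Alice. So Fact~\ref{fact:lookup} applies, again with $\ell=O(\sqrt m\log m)$.

The honest strategy is blind. If no $s$ makes the circuit accept, then some condition fails with probability $1-o(1)$. The value is then at least $3(1-2\gamma)$, and \eqref{eq:ratio} applies. The length and time analysis is unchanged.
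\end{proof}

\subsection{Longest Common Subsequence}

If substitutions cost $2$, the distance between $x,y\in\zo^n$ becomes $2(n-\mathrm{LCS}(x,y))$. The analysis carries over with all scores doubled. Use six spacers in each group $H_{g,j}$ instead of three. Lemma~\ref{lem:cell} then holds for cells of cost at most $5$, with the conclusion $2\ham(\beta,\beta')\le\cost(X)$, because distinct words of equal length are now at distance at least $2$. The threshold $3W$ in the definition of a hit becomes $6W$, and $w\ge12$ still suffices in Lemma~\ref{lem:leaf} and in Case 2. Hence, under SETH, distinguishing $\mathrm{LCS}(x,y)\ge(1-\kappa)n$ from $\mathrm{LCS}(x,y)<(1-(3-\eps)\kappa)n$ also takes time $n^{1-o(1)}$. In particular, binary LCS has no truly sublinear-time approximation within some fixed factor greater than $1$.

\appendix

\section{Missing Proofs from Section~\ref{sec:encode}}\label{app}

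\begin{proof}[Proof of Lemma~\ref{lem:code}]
Let $r=\lceil\gamma W\rceil$. The fraction of words in $\Gamma^W$ that share a subsequence of length $r$ with a given word is at most
\[
\binom Wr^2|\Gamma|^{-r}\le4^W\cdot2^{-3W}=2^{-W}.
\]
As long as fewer than $2^W$ words have been chosen, some word therefore shares no such subsequence with any of them. Choose the codewords greedily, by exhaustive search. This takes time $|\Gamma|^{O(W)}=2^{O(W)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cell}]
Every bit $\beta_j$ in a cell has a zero on both sides. So every maximal run of two or more ones in $y$ belongs to a spacer, and its length identifies that spacer. Consequently, the word $H_{g,j,f}$ occurs in $y$ only at its designated offset in cells with letter $g$.

Let $X=\cell(g,\beta)$ have cost at most $2$. In each group $H_{g,j}$, at least one of the three spacers has cost $0$; choose one. Its segment stays on one diagonal, and its image is the same spacer, at the same offset, in a cell of $y$ with letter $g$. Since cells of both strings start at multiples of $w$, this diagonal is a multiple of $w$. By Fact~\ref{fact:grid}, the diagonals of the chosen spacers differ by at most $2$, so they are all equal. Hence the images of the chosen spacers lie in a single cell $\cell(g,\beta')$ of $y$. We take this cell as the partner of $X$.

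For $1\le j\le|E|$, consider the factor of $X$ strictly between the chosen spacers of groups $j-1$ and $j$. It contains the bit $\beta_j$. Its segment starts and ends on the common diagonal, so its image is the corresponding factor of the partner. If $\beta_j\ne\beta'_j$, the two factors differ and the cost is at least $1$. These factors are disjoint for different $j$, which gives $\ham(\beta,\beta')\le\cost(X)$.

Finally, let $X_1$ precede $X_2$, both with partners. The image of the last chosen spacer of $X_1$ precedes the image of the first chosen spacer of $X_2$. The former lies in the last group of its cell, and the latter in the first group of its cell. So the partner of $X_1$ strictly precedes the partner of $X_2$.
\end{proof}

\end{document}
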